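\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\d}{{\rm d}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sL}{\underline{\sigma}}
\newcommand{\sU}{\overline{\sigma}}

\title{The persistence threshold for nonlinear stochastic heat equations with colored noise}
\author{Claude}
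\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact threshold between persistence and extinction for a class of nonlinear stochastic heat equations in transient dimensions. Only the slope of the noise coefficient at infinity matters, and the critical slope is the weak disorder threshold of the parabolic Anderson model. Below it, we classify the translation invariant equilibria and prove convergence to them. Above it, solutions die out. Earlier ergodic theorems for these equations required bounded second moments. The proofs combine a convex comparison principle with a continuum version of the Junk--Lacoin sharpness theorem, which we establish for noises that may have long-range correlations.
\end{abstract}

\section{Introduction}

We study nonnegative solutions of the stochastic heat equation
\begin{equation}\label{eq:she}
\frac{\partial}{\partial t}u_t(x)=-\nu(-\Delta)^{\alpha/2}u_t(x)+\sigma\big(u_t(x)\big)\dot F(t,x),\qquad t>0,\ x\in\R^d,
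\end{equation}
where $\nu>0$ and $0<\alpha\le 2$. The noise is $\dot F(t,x)=\partial_tB_t(x)$, for a centered Gaussian field $B$ with $\E[B_s(x)B_t(y)]=(s\wedge t)f(x-y)$. The following two hypotheses are in force throughout.

\begin{assumption}\label{as:f}
We have $d>\alpha$. The function $f$ is continuous and nonnegative definite, $f(0)>0$, and $0\le f(x)\le C(1+|x|)^{-\beta}$ for some $\beta>\alpha$.
\end{assumption}

\begin{assumption}\label{as:sigma}
The function $\sigma$ is Lipschitz on $[0,\infty)$ with constant $L$. Moreover $\sigma(0)=0$ and $\sigma(z)>0$ for $z>0$.
\end{assumption}

Let $p_t$ and $P_t$ be the heat kernel and the semigroup of $-\nu(-\Delta)^{\alpha/2}$. Solutions are understood in the mild sense of \cite{Wal,Dal}:
\[
u_t(x)=P_tu_0(x)+\int_0^t\!\int_{\R^d}p_{t-s}(x-y)\sigma\big(u_s(y)\big)F(\d s\,\d y).
\]
They form a Markov process on the cone $\cX$ of nonnegative functions in $L^1(\rho\,\d x)$, where $\rho(x)=(1+|x|)^{-d-\alpha}$. Random initial data are always independent of the noise. We call a random $u_0\in\cX$, or its law, \emph{homogeneous} if the law is invariant under spatial translations, and \emph{ergodic} if it is also ergodic for them. Its \emph{mean} is $\E\int_{[0,1)^d}u_0$.

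The mean of a homogeneous solution is constant in time. The solution may \emph{persist}, approaching an equilibrium with that mean. It may also \emph{die out}, tending to zero in probability while its mean is carried by ever rarer peaks. The problem is to decide which of these happens for a given $\sigma$, and to describe the equilibria.

Much is known when $\sigma(z)=\lambda z$. This is the parabolic Anderson model (PAM), whose two phases are the weak and strong disorder phases of a directed polymer; see \cite{CY,GdH} for the lattice and \cite{MSZ} for the continuum. Let $Z^\lambda$ be the solution of the PAM with $Z^\lambda_0\equiv1$, and for real $m>1$ set
\begin{align*}
\lambda_c&:=\sup\big\{\lambda\ge0:\ \{Z^\lambda_t(0)\}_{t\ge0}\text{ is uniformly integrable}\big\},\\
\lambda_m&:=\sup\big\{\lambda\ge0:\ \textstyle\sup_t\E[Z^\lambda_t(0)^m]<\infty\big\}.
\end{align*}
Clearly $\lambda_m\le\lambda_c$.

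For nonlinear $\sigma$, the ergodic theorems that we know of all rest on bounded second moments. On the lattice they are due to Shiga \cite{Shi} and to Cox and Greven \cite{CG}. In the continuum, invariant measures were constructed for sufficiently weak noise in \cite{TZ,GL,CE,COTX}; see the introduction of \cite{AT} for a recent account. The closest work to ours is that of Joseph, Khoshnevisan, Kim and Mueller \cite{JKKM}, who develop the ergodic theory in the weak-noise regime. H.~Chen \cite{Che} describes the invariant measures on more general spaces, also under a second moment condition. In the other direction, the comparison theorems of \cite{CFG,CK} give extinction when $\sigma$ lies above a supercritical linear function on the whole half-line.

We show that the phase is determined by the two numbers
\[
\sL:=\liminf_{z\to\infty}\frac{\sigma(z)}z,\qquad \sU:=\limsup_{z\to\infty}\frac{\sigma(z)}z .
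\]
For the first theorem, extend the noise to negative times.

\begin{theorem}\label{thm:persist}
Suppose that $\sU<\lambda_c$.
\begin{enumerate}
\item[(i)] Let $\theta\in[0,\infty)$. As $s\to\infty$, the solution started from the constant $\theta$ at time $-s$ converges in $L^1(\P)$, at every $(t,x)$, to a space-time stationary solution $U^\theta$. The law $\pi_\theta$ of $U_0^\theta$ is an ergodic invariant measure with mean $\theta$.
\item[(ii)] If $u_0$ is ergodic with mean $\theta<\infty$, then $\E|u_t(x)-U^\theta_t(x)|\to0$ as $t\to\infty$.
\item[(iii)] The homogeneous invariant probability measures on $\cX$ are exactly the mixtures of the measures $\pi_\theta$, $0\le\theta<\infty$.
\end{enumerate}
\end{theorem}

The constant $\lambda_c$ cannot be improved.

\begin{theorem}\label{thm:extinct}
Suppose that $\sL>\lambda_c$. If $u_0$ is bounded, or homogeneous with finite mean, then $u_t(x)\to0$ in probability as $t\to\infty$, for every $x$. In particular, the point mass at $0$ is the only homogeneous invariant measure with finite mean.
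\end{theorem}

\begin{remark}
The Lipschitz constant appears in neither theorem. Every $\sigma$ with $\sigma(z)=o(z)$ gives persistence, however strong the noise. A supercritical slope at infinity gives extinction, however small $\sigma$ is on a bounded interval. If $\sigma(z)/z$ has a limit, the only case left undecided is that in which the limit equals $\lambda_c$.
\end{remark}

The same rule governs each moment.

\begin{theorem}\label{thm:moments}
Let $m>1$. If $\sU<\lambda_m$ and $u_0$ is bounded, then $\sup_{t,x}\E[u_t(x)^m]<\infty$. If $\sL>\lambda_m$ and $u_0$ is homogeneous and not almost surely zero, then there is $c>0$ such that $\E[u_t(x)^m]\ge ce^{ct}$ for all $t\ge1$.
\end{theorem}

Thus, when $\lambda_2<\sL\le\sU<\lambda_c$, the measures $\pi_\theta$ with $\theta>0$ have infinite variance, and second moment methods cannot reach them. For the nearest neighbor lattice model, which we discuss in Section \ref{sec:ext}, it is known that $\lambda_2<\lambda_c$ \cite{BS1,BS2}.

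To make Theorems \ref{thm:persist} and \ref{thm:extinct} meet at the same value, we must show that the transition of the PAM itself is sharp. Junk and Lacoin \cite{JL1,JL2} proved this for lattice polymers in independent environments. We need it in the continuum, with correlations that need not be integrable.

\begin{theorem}\label{thm:pam}
We have $0<\lambda_c<\infty$, and $\lambda_m=\lambda_c$ for $1<m\le1+\alpha/d$. If $\lambda>\lambda_c$, then $\E[Z_t^\lambda(0)^\gamma]$ decays exponentially in $t$ for some $\gamma\in(0,1)$.
\end{theorem}

Our starting point is the idea of Foondun, Joseph and Li \cite{FJL}, which builds on \cite{CFG,JKM} and was developed further in \cite{CK}. One interpolates between two evolutions, uses convexity to find the sign of the derivative, and so transfers sharp information from the PAM to a nonlinear equation. Those papers require the two coefficients to be ordered everywhere, whereas ours are ordered only near infinity. We therefore prove a version for random coefficients and apply it to processes derived from $u$. For persistence we apply it to $u$ plus a constant. For extinction we apply it to the descendants of each unit cube that carries a large mass. A third application replaces the spatial independence used in \cite{JL1}.

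Several other ideas are borrowed. The route to Theorem \ref{thm:pam}, through rare high peaks and the exponent $1+\alpha/d$, is that of \cite{Jun,JL1}, although we carry it out with an entropy estimate. The use of a quadratic functional to detect peaks goes back to Carmona and Hu \cite{CH}, and the finite-time fractional moment criterion to Comets and Vargas \cite{CV}. The coupling in Section \ref{sec:persist} is a quantitative form of the one in \cite{CG,Shi}.

The paper is organized as follows. Section \ref{sec:linear} contains the comparison principle. In Section \ref{sec:pam} we derive finite-time criteria for the supercritical PAM. Theorem \ref{thm:persist} is proved in Section \ref{sec:persist} and the other three theorems in Section \ref{sec:rest}. Section \ref{sec:ext} discusses the scope of the method.

We write $\|X\|_m$ for the $L^m(\P)$ norm, $\la g,h\ra=\int gh$, and $\la N\ra$ for the quadratic variation of a martingale $N$. For $k\in\Z^d$, let $\chi_k$ be the indicator of $k+[0,1)^d$. Put $\chi=\chi_0$ and $[g]_k=\la g,\chi_k\ra$. The set of probability densities vanishing outside $[0,1)^d$ is denoted by $\cP$. The constants $c,C$, and those implicit in $\lesssim$, may differ at each occurrence.

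\section{Linear equations with random coefficients}\label{sec:linear}

Let $a$ be a bounded predictable field, and consider
\begin{equation}\label{eq:lin}
w_t(x)=P_tw_0(x)+\int_0^t\!\int_{\R^d}p_{t-s}(x-y)a_s(y)w_s(y)F(\d s\,\d y),
\end{equation}
where $w_0$ is nonrandom and $|w_0|\in\cX$. Solutions of \eqref{eq:she} and \eqref{eq:lin} are sought among predictable fields with $\|w_t(x)\|_2\lesssim P_tg(x)$ on bounded time intervals, for some $g\in\cX$. Random initial data are handled by conditioning. When $a\equiv\lambda\ge0$ and $w_0=g$, we denote the solution by $v^g$. Suppressing $\lambda$, we write
\[
Z_t=v_t^1,\qquad M_t^g=\la v_t^g,1\ra,\qquad M_t=M_t^\chi .
\]
The purpose of this section is to prove the following comparison principle.

\begin{theorem}\label{thm:comp}
Let $\Phi$ be convex and continuous on $[0,\infty)$. Let $g,\phi\in\cX$ and $t>0$ satisfy $\la g,P_t\phi\ra<\infty$.
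\begin{enumerate}
\item[(i)] Let $w=w^1+\dots+w^n$ with $w_0=g$. Suppose that the $w^i$ are nonnegative solutions of \eqref{eq:lin}, driven by independent copies of $F$, with coefficients $|a^i|\le\lambda$. Then
\[
\E\Phi\big(\la w_t,\phi\ra\big)\le\E\Phi\big(\la g,v_t^\phi\ra\big).
\]
\item[(ii)] If $w$ solves \eqref{eq:lin} with $w_0=g$ and $a\ge\lambda$, then the reverse inequality holds.
\end{enumerate}
\end{theorem}

We will run $w$ up to time $s$, run the PAM for the remaining time, and differentiate in $s$. Since the second evolution is linear, the convexity that this argument needs is automatic. For constant coefficients, part (i) is a relative of Kahane's inequality \cite{Kah}.

We first collect some basic facts. We have $p_t(x)=t^{-d/\alpha}p_1(t^{-1/\alpha}x)$, where $p_1$ is positive, continuous and radial, and $p_1\lesssim\rho$. Hence $P_t\rho\lesssim\rho$ for bounded $t$, and for $g\in\cX$ the function $P_tg(x)$ is finite and continuous on $t>0$. For every $T$ there is $b_T>0$ such that
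\begin{equation}\label{eq:b}
P_t\chi\ge b_T\chi\quad(0\le t\le T),\qquad f*\chi\ge b_T\chi .
\end{equation}
Put $\cQ(g)=\iint g(x)g(y)f(x-y)\,\d x\,\d y$. Since $0\le f\le f(0)$, we have $\cQ(g)\le\cQ(|g|)\le f(0)\|g\|_{L^1}^2$, and $\cQ$ is increasing and superadditive on nonnegative functions. For $m\ge2$ and a predictable field $\xi$, the inequalities of Burkholder and Minkowski give
\begin{equation}\label{eq:bdg}
\Big\|\int_0^t\!\int\xi_s(y)F(\d s\,\d y)\Big\|_m^2\le C_m\int_0^t\cQ\big(\|\xi_s(\cdot)\|_m\big)\,\d s .
\end{equation}
In particular, if $\|\xi_s(y)\|_m\le e(s)P_sg(y)$, then
\begin{equation}\label{eq:conv}
\Big\|\int_0^t\!\int p_{t-s}(x-y)\xi_s(y)F(\d s\,\d y)\Big\|_m^2\le C_mf(0)\,\big(P_tg(x)\big)^2\int_0^te(s)^2\,\d s .
\end{equation}

\begin{lemma}\label{lem:basic}
Equation \eqref{eq:lin} has a unique solution. It is linear in $w_0$ and has the following properties.
\begin{enumerate}
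\item[(i)] For $m\ge1$ and $0<t\le T$, we have $\|w_t(x)\|_m\le CP_t|w_0|(x)$, where $C$ depends only on $m$, $T$, $f(0)$ and the bound on $a$. For fixed $x$, the map $(t,h)\mapsto P_hw_t(x)$ is continuous in $L^2(\P)$ on $t>0$, $h\ge0$.
\item[(ii)] If $\phi\ge0$ and $\la|w_0|,P_t\phi\ra<\infty$, then for $s\le t$,
\[
\la w_s,P_{t-s}\phi\ra=\la w_0,P_t\phi\ra+\int_0^s\!\int a_r(y)w_r(y)P_{t-r}\phi(y)F(\d r\,\d y).
\]
This is a martingale with quadratic variation $\int_0^s\cQ(a_rw_rP_{t-r}\phi)\,\d r$. One may also take $\phi$ to be a point mass.
\item[(iii)] If $w_0\ge0$, then $w_t(x)\ge0$ almost surely, for every $(t,x)$.
\item[(iv)] If $w_0\in L^1(\R^d)$, then $w$ has a version with continuous paths in $L^1(\R^d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Existence, uniqueness and the moment bound follow from \eqref{eq:conv} by Picard iteration and Gronwall's inequality. The stochastic Fubini theorem gives (ii). In particular, $P_hw_t(x)-P_{t+h}w_0(x)$ is the stochastic integral over $[0,t]$ of $p_{t+h-s}(x-y)a_s(y)w_s(y)$. By Scheff\'e's lemma, $r\mapsto p_{r-s}(x-\cdot)P_s|w_0|$ is continuous in $L^1(\R^d)$ for $r>s$, and its norm is $P_r|w_0|(x)$. The continuity in (i) now follows from \eqref{eq:bdg} and dominated convergence.

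For (iii) we approximate by systems of SDEs. By (i) and density, we may assume that $w_0$ is bounded and uniformly continuous. Fix $\delta>0$ and put $\underline t=\delta\lfloor t/\delta\rfloor$. Starting from $w_0$, let $w^\delta$ solve $\d w_t^\delta(x)=a_t(x)w_t^\delta(x)\,\d B_t(x)$ between consecutive multiples of $\delta$, and apply $P_\delta$ at each positive multiple. Both steps preserve nonnegativity, and $\|w_t^\delta(x)\|_2$ is bounded uniformly in $\delta$, $x$ and $t\le T$. By induction,
\[
w^\delta_t(x)=P_{\underline t}w_0(x)+\int_0^{\underline t}\!\int p_{\underline t-\underline s}(x-y)a_s(y)w_s^\delta(y)F(\d s\,\d y)+\int_{\underline t}^ta_s(x)w^\delta_s(x)\,\d B_s(x).
\]
Therefore $e(t)=\sup_x\|w_t^\delta(x)-w_t(x)\|_2^2$ satisfies
\[
e(t)\lesssim\|P_{\underline t}w_0-P_tw_0\|_{L^\infty}^2+\delta+\int_0^{\underline t}\|p_{\underline t-\underline s}-p_{t-s}\|_{L^1}^2\,\d s+\int_0^te(s)\,\d s .
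\]
The first three terms tend to zero with $\delta$, uniformly for $t\le T$. Gronwall's inequality gives (iii).

For (iv) we use the factorization method \cite{DZ}. It gives $w_t-P_tw_0=c\int_0^t(t-s)^{-3/4}P_{t-s}\xi_s\,\d s$, where
\[
\xi_s(x)=\int_0^s\!\int(s-r)^{-1/4}p_{s-r}(x-y)a_r(y)w_r(y)F(\d r\,\d y).
\]
By \eqref{eq:bdg}, $\|\xi_s(x)\|_8\lesssim P_s|w_0|(x)$. Hence $\xi\in L^8([0,T];L^1(\R^d))$ almost surely, and this makes the time integral continuous in $L^1(\R^d)$.
\end{proof}

Extend $\sigma$ by zero to the negative axis. Estimate \eqref{eq:conv} also gives existence and uniqueness for \eqref{eq:she}, and hence the Markov property and translation covariance. The solution satisfies \eqref{eq:lin} with $a=\sigma(u)/u$, where $0/0=0$, so it is nonnegative. The difference of two solutions satisfies \eqref{eq:lin} with some $|a|\le L$. It follows from Lemma \ref{lem:basic} that \eqref{eq:she} preserves the order of initial data and that
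\begin{equation}\label{eq:contract}
\E|u_t(x)-\tilde u_t(x)|\le P_t|u_0-\tilde u_0|(x).
\end{equation}
In particular the PAM is a Feller process on $L^1(\R^d)$ with continuous paths, so it is strong Markov.

\begin{proof}[Proof of Theorem \ref{thm:comp}]
The function $\Phi$ is an increasing limit of maxima of finitely many affine functions. After smoothing these, we may assume that $\Phi''$ is bounded and continuous. Let $v=v^\phi$ be independent of $w$, and set
\[
J(s)=\E\Phi\big(\la w_s,v_{t-s}\ra\big),\qquad \Gamma(\xi)=\E\big[\Phi''(\la\xi,1\ra)\cQ(\xi)\big].
\]
The functional $\Gamma$ is continuous on the nonnegative elements of $L^2(\P;L^1(\R^d))$.

Let $0\le s<s+h\le t$ and $r=t-s-h$. For $0\le q\le h$ put
\[
\xi_q=w_{s+q}\,P_{h-q}v_r,\qquad\xi_q'=v_{r+q}\,P_{h-q}w_s .
\]
Conditionally on $v$, the process $\la\xi_q,1\ra$ is a martingale in $q$. Conditionally on $w$, so is $\la\xi'_q,1\ra$. Both start at $\la w_s,P_hv_r\ra$. It\^o's formula therefore gives
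\begin{equation}\label{eq:interp}
J(s+h)-J(s)=\frac12\int_0^h\Big\{\E\Big[\Phi''(\la\xi_q,1\ra)\sum_i\cQ\big(a^i_{s+q}w^i_{s+q}P_{h-q}v_r\big)\Big]-\lambda^2\Gamma(\xi_q')\Big\}\,\d q .
\end{equation}
The sum over $i$ is at most $\lambda^2\cQ(\xi_q)$ in case (i). In case (ii) it has a single term, which is at least $\lambda^2\cQ(\xi_q)$.

By independence and Lemma \ref{lem:basic}(i), each of $\|\xi_q(x)\|_2$ and $\|\xi'_q(x)\|_2$ is bounded by $CP_{s'}g(x)P_{t-s'}\phi(x)$ for some $s'\in[s,s+h]$. All of these majorants have integral $C\la g,P_t\phi\ra$. Hence \eqref{eq:interp} shows that $J$ is Lipschitz on $[0,t]$.

Now fix $s\in(0,t)$ and let $h\downarrow0$, with $q\le h$. The majorants converge pointwise, and hence in $L^1(\R^d)$. Also $\xi_q(x)$ and $\xi'_q(x)$ converge to $w_s(x)v_{t-s}(x)$ in $L^2(\P)$. So $\xi_q$ and $\xi_q'$ have the same limit in $L^2(\P;L^1(\R^d))$, and $\sup_{q\le h}|\Gamma(\xi_q)-\Gamma(\xi_q')|\to0$. Thus $J'\le0$ almost everywhere in case (i), and $J'\ge0$ almost everywhere in case (ii). It remains to compare $J(t)$ with $J(0)$.
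\end{proof}

We record the consequences that will be used repeatedly.

\begin{lemma}\label{lem:cons}
Let $\Phi\ge0$ be convex and nondecreasing on $[0,\infty)$.
\begin{enumerate}
\item[(i)] (Duality.) For $g,\phi$ as in Theorem \ref{thm:comp}, the variables $\la v_t^g,\phi\ra$ and $\la g,v_t^\phi\ra$ have the same law.
\item[(ii)] If $w_0\equiv\theta\ge0$ and $|a|\le\lambda$, then $\E\Phi(w_t(x))\le\E\Phi(\theta Z_t(0))$.
\item[(iii)] There is $c_0>0$ such that $\E\Phi(\la v_{t+1}^g,\phi\ra)\ge\E\Phi(c_0\la v_t^\chi,\phi\ra)$ for all $t\ge0$, $g\in\cP$ and bounded $\phi\ge0$.
\item[(iv)] We have $\E\Phi(M_t)\le\E\Phi(Z_t(0))$. For $m\ge1$, we have $\|Z_{t+1}(0)\|_m\lesssim\|M_t\|_m$ uniformly in $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $a\equiv\lambda$, both parts of Theorem \ref{thm:comp} apply, and this gives (i). For (ii), the theorem, duality and Jensen's inequality give
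\[
\E\Phi(P_hw_t(x))\le\E\Phi(\theta P_hZ_t(x))\le\E\Phi(\theta Z_t(0)).
\]
Let $h\downarrow0$ and use Fatou's lemma.

For (iii), choose $c_0$ so that $P_1g\ge c_0\chi$ for all $g\in\cP$. Then $\E[\la g,v_{t+1}^\phi\ra\mid\cF_t]=\la P_1g,v_t^\phi\ra\ge c_0\la\chi,v_t^\phi\ra$. Apply Jensen's inequality, and then duality on both sides.

Finally, each $[Z_t]_k$ has the law of $M_t$, so the first claim in (iv) is Jensen's inequality. The second follows from $\E[Z_{t+1}(0)^m\mid\cF_t]\lesssim(P_1Z_t(0))^m$ and the bound
\begin{equation}\label{eq:cubes}
P_1g(0)\lesssim\sum_k\rho(k)[g]_k,\qquad g\in\cX,
\end{equation}
since $\rho$ is summable.
\end{proof}

By part (ii), $Z^\lambda_t(0)$ is uniformly integrable for every $\lambda<\lambda_c$, and is bounded in $L^m(\P)$ for every $\lambda<\lambda_m$.

\section{The supercritical parabolic Anderson model}\label{sec:pam}

The thresholds $\lambda_c$ and $\lambda_m$ are defined through an infinite time horizon, but a high peak of \eqref{eq:she} resembles the PAM only for a limited time. In this section we show that supercriticality can be detected in finite time through the quantities
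\[
S_\gamma(t,g):=\sum_{k\in\Z^d}\E\big([v_t^g]_k^\gamma\big),\qquad H_t(g):=\E\big[M_t^g\log M_t^g\big],
\]
where $g$ is a probability density. Note that $S_1=1$, and that $H_t(g)$ is nonnegative and nondecreasing in $t$.

Choose $q$ with $\max(1,d/\beta)<q<d/\alpha$. Then $f\in L^q(\R^d)$, so $\|P_{2s}f\|_{L^\infty}\lesssim\min(1,s^{-d/(\alpha q)})$. Hence
\begin{equation}\label{eq:green}
\int_0^\infty\|P_{2s}f\|_{L^\infty}\,\d s<\infty .
\end{equation}

\begin{lemma}\label{lem:quad}
There is a countable set $\cN$ with the following property. If $\lambda\notin\cN$, then there is a continuous function $\psi$, vanishing at infinity, such that
\[
(M_t^g)^2+\la v_t^g,\psi*v_t^g\ra
\]
is a continuous martingale for every nonnegative $g\in L^1(\R^d)$.
\end{lemma}

\begin{proof}
For $s>0$, the operator $h\mapsto P_{2s}(fh)$ maps the unit ball of $C_b(\R^d)$ to an equicontinuous family dominated by $P_{2s}f\in C_0(\R^d)$. It is therefore compact, and it is norm continuous in $s$. By \eqref{eq:green}, the operator $Gh=\int_0^\infty P_{2s}(fh)\,\d s$ is compact on $C_b(\R^d)$, with range in $C_0(\R^d)$. By the Fredholm alternative, the equation $h=1+\lambda^2Gh$ has a solution for all $\lambda$ outside a countable set. The solution may change sign. Put $\psi=h-1$, so that the process in the statement is $\la v_t^g,h*v_t^g\ra$.

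Consider the equation
\[
y_t=P_{2t}y_0+\lambda^2\int_0^tP_{2(t-s)}(fy_s)\,\d s .
\]
In both $L^1(\R^d)$ and $L^\infty(\R^d)$, iteration gives a unique locally bounded solution $y_t=\mathcal T_ty_0$. The resulting series shows that $\mathcal T_t$ is symmetric. The constant path $y_t=h$ is a solution, so $\mathcal T_th=h$. By the It\^o isometry, $y_t(z)=\E\int v_t^g(x+z)v_t^g(x)\,\d x$ is a solution in $L^1(\R^d)$. For this solution,
\[
\E\la v_t^g,h*v_t^g\ra=\la\mathcal T_ty_0,h\ra=\la y_0,h\ra=\la g,h*g\ra .
\]
The Markov property and Lemma \ref{lem:basic}(iv) finish the proof.
\end{proof}

The second term in this martingale is small relative to the first unless a single cube holds a fixed fraction of the mass. So the total mass can become large only by forming a peak, and the formation of peaks can be iterated.

\begin{proposition}\label{prop:growth}
Let $\lambda\notin\cN$ and $1<r<m$. If $\sup_t\E[M_t^r]=\infty$, then $\limsup_{n\to\infty}n^{-1}\log S_m(n,\chi)>0$.
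\end{proposition}

\begin{proof}
\emph{Step 1: a large mass forces a peak.} Fix $g\in\cP$ and $T>0$. Put $I_t=\la v_t^g,\psi*v_t^g\ra$ and $Y_t=\max_k[v_t^g]_k$. Let $M^*$ and $Y^*$ be the maxima over $[0,T]$ of the continuous processes $M^g$ and $Y$. Since $\psi$ is bounded and vanishes at infinity, for every $\epsilon>0$ we have
\[
|I_t|\le\epsilon(M_t^g)^2+C_\epsilon M_t^gY_t .
\]
Let $\eta=2^{-r-1}$. We can thus choose $\delta>0$, independent of $g$ and $T$, such that $|I_t|\le\eta z^2/2$ whenever $M_t^g\le2z$ and $Y_t\le\delta z$. For $z\ge1$ define
\[
\tau=\inf\{t:M_t^g\ge z\}\wedge T,\qquad\tau'=\inf\{t\ge\tau:M_t^g\ge2z\text{ or }Y_t\ge\delta z\}\wedge T .
\]
If $\tau'>\tau$, then $M^*\ge z$ and $|I_\tau-I_{\tau'}|\le\eta z^2$. Optional stopping and Lemma \ref{lem:quad} give
\[
z^2\,\P(M^*\ge2z,\ Y^*<\delta z)\le\E(M^g_{\tau'}-M^g_\tau)^2=\E(I_\tau-I_{\tau'})\le\eta z^2\,\P(M^*\ge z).
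\]
Multiply by $rz^{r-3}$ and integrate over $z\ge1$ to get
\[
2^{-r}\E(M^*)^r-1\le\eta\,\E(M^*)^r+\delta^{-r}\E(Y^*)^r .
\]
Here $\E(M^*)^r$ is finite, and for $T\ge1$ it is at least $c_0^r\E[M_{T-1}^r]$ by Lemma \ref{lem:cons}(iii). It follows that
\begin{equation}\label{eq:Lambda}
\Lambda(T):=\inf_{g\in\cP}\E(Y^*)^r\longrightarrow\infty\qquad\text{as }T\to\infty .
\end{equation}

\emph{Step 2: iteration.} Fix an integer $T$ with $\Lambda(T)>2^r+2\sum_{j\ge1}2^{(j+1)r-jm}$, and take $g=\chi$. Let $\tau$ be any bounded stopping time, and let $Y^\sharp$ be the maximum of $Y$ over $[\tau,\tau+T]$. Restrict $v^\chi_\tau$ to a cube of maximal mass. Monotonicity and the strong Markov property then give $\E[(Y^\sharp)^r\mid\cF_\tau]\ge\Lambda(T)Y_\tau^r$. By the choice of $T$, almost surely there is $j\ge1$ such that
\[
2^{jm}\,\P(Y^\sharp\ge2^jY_\tau\mid\cF_\tau)\ge2 .
\]
The least such $j$ is $\cF_\tau$-measurable. Let $\tau'$ be the first time after $\tau$ at which $Y\ge2^jY_\tau$, capped at $\tau+T$. Then $\E[Y_{\tau'}^m]\ge2\E[Y_\tau^m]$. Starting from $\tau_0=0$, we obtain stopping times $\tau_n\le nT$ with $\E[Y_{\tau_n}^m]\ge2^n$.

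By \eqref{eq:b}, the conditional mean of $[v^\chi_{\lceil\tau_n\rceil}]_k$ given $\cF_{\tau_n}$ is at least $b_1[v^\chi_{\tau_n}]_k$. Jensen's inequality gives
\[
\sum_{i=0}^{nT}S_m(i,\chi)\ge\E\sum_k[v^\chi_{\lceil\tau_n\rceil}]_k^m\ge b_1^m2^n,
\]
which proves the proposition.
\end{proof}

We next show that if $H_T$ grows slowly, then peaks are rare. Each space-time location at which a peak could form contributes to $H_T$. The comparison principle allows us to add these contributions even though the noise is correlated.

\begin{proposition}\label{prop:entropy}
Suppose that $H_T(\chi)\lesssim\log T$ for $T\ge2$. Then for $1<m<1+\alpha/d$, we have $\E[M_t^m]\lesssim t$ for $t\ge1$.
\end{proposition}

\begin{proof}
Let $Z'$ be an independent copy of $Z$. By the Markov property and duality, $(M_s,M_{s+t})$ has the law of $(\la v_s^\chi,1\ra,\la v_s^\chi,Z_t'\ra)$. Given $Z'$, the latter pair has mean $(1,\la P_s\chi,Z'_t\ra)$. Since $(x,y)\mapsto y\log(y/x)$ is jointly convex, Jensen's inequality and duality give
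\begin{equation}\label{eq:time}
H_{s+t}(\chi)-H_s(\chi)=\E\Big[M_{s+t}\log\frac{M_{s+t}}{M_s}\Big]\ge H_t(P_s\chi).
\end{equation}

Let $R\ge1$ be an integer, and let $R^\alpha\le s\le2R^\alpha$. By scaling, $P_s\chi\ge\epsilon:=c_1R^{-d}$ on $[0,R)^d$, where $c_1>0$ does not depend on $R$ or $s$. So $P_s\chi$ is the sum of $R^d$ pieces $\epsilon\chi_k$ and a nonnegative remainder. Evolve the pieces by the PAM with independent noises, and evolve the remainder with $a=0$. At time $t$ the total mass is
\[
X=1+\epsilon\sum_{i=1}^{R^d}(X_i-1),
\]
where the $X_i$ are independent copies of $M_t$. Theorem \ref{thm:comp}(i) and duality give $H_t(P_s\chi)\ge\E[X\log X]$.

Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals. The marginal densities of $X$ are $\E[X\mid X_i]=1+\epsilon(X_i-1)$. The function $\ell(y)=(1+y)\log(1+y)-y$ is nonnegative, and it is increasing for $y\ge0$. Therefore
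\begin{equation}\label{eq:space}
H_t(P_s\chi)\ge R^d\,\E\ell\big(\epsilon(M_t-1)\big)\ge\ell(1)R^d\,\P(M_t\ge c_2R^d),
\end{equation}
where $c_2=1+1/c_1$.

If $R^\alpha\ge t$, then $[R^\alpha,2R^\alpha]$ contains at least $R^\alpha/(2t)$ consecutive intervals of length $t$. Sum \eqref{eq:time} over them, and use \eqref{eq:space} and the hypothesis. This gives
\[
\P(M_t\ge c_2R^d)\lesssim t\,R^{-d-\alpha}\log(2R).
\]
If $R^\alpha<t$, the same bound follows from Markov's inequality. Hence
\[
\E[M_t^m]\lesssim1+t\sum_{R\ge1}R^{dm-1-d-\alpha}\log(2R),
\]
and the series converges because $dm<d+\alpha$.
\end{proof}

\begin{lemma}\label{lem:crit}
There is a constant $C_*$, depending only on $d$, $\alpha$ and $\nu$, with the following property. If $\inf_{g\in\cP}H_T(g)>C_*\log T$ for some $T\ge2$, then
\begin{equation}\label{eq:frac}
\sup_{g\in\cP}S_\gamma(T,g)<1\qquad\text{for some }\gamma\in\Big(\frac d{d+\alpha},1\Big).
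\end{equation}
\end{lemma}

\begin{proof}
Write $V_k=[v_T^g]_k$, and normalize $r_k=c\rho(k)$ to have sum one. The log-sum inequality gives $\sum_kV_k\log(V_k/r_k)\ge M_T^g\log M_T^g$. By scaling,
\[
\sum_k\E[V_k]\log(1/r_k)\le C+C\int p_T(x)\log(1+|x|)\,\d x\le C_*\log T .
\]
So the hypothesis implies that $\eta:=\inf_{g\in\cP}\E\sum_kV_k\log V_k>0$.

Fix $\gamma_0\in(d/(d+\alpha),1)$. For $0<\delta\le(1-\gamma_0)/2$ and $z\ge0$, Taylor's formula in $\delta$ gives
\[
z^{1-\delta}\le z-\delta z\log z+C\delta^2(z^{\gamma_0}+z^2).
\]
Lemma \ref{lem:basic}(i) gives $\|V_k\|_2\lesssim\rho(k)$ uniformly in $g\in\cP$, and $\rho^{\gamma_0}$ is summable. Hence $S_{1-\delta}(T,g)\le1-\delta\eta+C\delta^2$, and we take $\delta$ small.
\end{proof}

We can now assemble the finite-time criteria.

\begin{theorem}\label{thm:finite}
Put $m_0=1+\alpha/d$.
\begin{enumerate}
\item[(i)] If $m>1$ and $\lambda>\lambda_m$, then $\inf_{g\in\cP}S_m(T,g)\ge4$ for some $T\ge1$.
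\item[(ii)] If $\lambda>\lambda_{m_0}$, then \eqref{eq:frac} holds for some $T\ge2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:comp} and duality, $S_\gamma$ is nondecreasing in $\lambda$ when $\gamma>1$, and nonincreasing when $\gamma<1$. After decreasing $\lambda$ slightly, we may therefore assume that $\lambda\notin\cN$.

Let $\lambda_m<\lambda'<\lambda$, and let $M'$ be the mass process with parameter $\lambda'$. By Lemma \ref{lem:cons}(iv), $M'$ is unbounded in $L^m(\P)$. Picard iteration shows that the $n$th Wiener chaos component of $M'_t$ is $(\lambda'/\lambda)^n$ times that of $M_t$. Nelson's hypercontractivity theorem \cite{Nel} states that, for $1<r<m$, multiplying the $n$th chaos by $\zeta^n$ for all $n$ is a contraction from $L^r(\P)$ to $L^m(\P)$ when $\zeta^2\le(r-1)/(m-1)$. Hence $M$ is unbounded in $L^r(\P)$ for $r=1+(m-1)(\lambda'/\lambda)^2<m$.

By Proposition \ref{prop:growth}, $S_m(n,\chi)$ is unbounded. Lemma \ref{lem:cons}(iii) gives $S_m(n+1,g)\ge c_0^mS_m(n,\chi)$ for $g\in\cP$. This proves (i).

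For (ii), take $m=m_0$ above and choose $m'\in(r,m_0)$. By Proposition \ref{prop:growth}, $\E[M_n^{m'}]\ge S_{m'}(n,\chi)$ grows exponentially along a subsequence. Proposition \ref{prop:entropy} then shows that $H_T(\chi)/\log T$ is unbounded on $T\ge2$. Lemma \ref{lem:cons}(iii), with $\Phi(z)=(z\log z)_+$, gives $H_{T+1}(g)\ge c_0H_T(\chi)-2$ for all $g\in\cP$. So Lemma \ref{lem:crit} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:persist}}\label{sec:persist}

Fix $\lambda\in(\sU,\lambda_c)$, and choose $K>0$ such that $\sigma(z)\le\lambda(z+K)$ for all $z\ge0$. Then $u+K$ solves \eqref{eq:lin} with
\[
a=\frac{\sigma(u)}{u+K}\in[0,\lambda].
\]
Let $u^\theta$ be the solution of \eqref{eq:she} with $u_0\equiv\theta$. Lemma \ref{lem:cons}(ii) gives
\begin{equation}\label{eq:ui}
\E\Phi\big(u^\theta_t(x)+K\big)\le\E\Phi\big((\theta+K)Z_t(0)\big)
\end{equation}
for convex nondecreasing $\Phi\ge0$. In particular, $\{u_t^\theta(0)\}_{t\ge0}$ is uniformly integrable.

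Call a family of homogeneous initial laws with mean $\theta$ \emph{uniform} if
\begin{equation}\label{eq:uniform}
\lim_{A\to\infty}\sup\E\big[(u_0-A)_+\big]_0=0,\qquad\lim_{\tau\to\infty}\sup\E|P_\tau u_0(0)-\theta|=0,
\end{equation}
where the suprema are over the family. By scaling,
\begin{equation}\label{eq:shift}
\|p_\tau(\cdot+y)-p_\tau\|_{L^1}\to0\qquad\text{as }\tau\to\infty,
\end{equation}
locally uniformly in $y$. By the mean ergodic theorem, a single ergodic law with mean $\theta$ is therefore a uniform family. Our first lemma shows that spatial averages remain close to $\theta$ at all times.

\begin{lemma}\label{lem:average}
As $\tau\to\infty$, we have $\sup_{s\ge0}\E|P_\tau u_s(0)-\theta|\to0$, uniformly over initial laws in a uniform family.
\end{lemma}

\begin{proof}
We first show that $\omega(\tau):=\sup_s\E|M_s^{p_\tau}-1|$ tends to zero. Let $\bar p_\tau=\sum_k[p_\tau]_k\chi_k$. By linearity and translation covariance, for $s\ge S$,
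\[
\E|M_s^{p_\tau}-1|\le\E|M_S^{p_\tau}-1|+2\|p_\tau-\bar p_\tau\|_{L^1}+\E|M_s-M_S| .
\]
The left side is nondecreasing in $s$. For fixed $S$, the square of the first term on the right is at most $C_S\int_0^S\cQ(p_{\tau+q})\,\d q$. This tends to zero by \eqref{eq:green}, since $\cQ(p_\tau)=P_{2\tau}f(0)$. The second term tends to zero by \eqref{eq:shift}. By Lemma \ref{lem:cons}(iv), $M$ is a uniformly integrable martingale, so the third term is uniformly small for large $S$. Thus $\omega(\tau)\to0$.

Now condition on $u_0$ and put $g=u_0+K$. Apply Theorem \ref{thm:comp}(i) to $u+K$, with $\phi=p_\tau$ and $\Phi(z)=|z-\la g,p_{\tau+s}\ra|$. This gives
\begin{equation}\label{eq:avg}
\E|P_\tau u_s(0)-P_{\tau+s}u_0(0)|\le\E\big|\la g,v_s^{p_\tau}-p_{\tau+s}\ra\big| .
\end{equation}
Write $g=(g\wedge A)+(g-A)_+$. After averaging over $u_0$, the second part contributes at most $2\E[(g-A)_+]_0$ to the right side.

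For the first part, consider the nonnegative martingale $N_q=\la v_q^{p_\tau},P_{s-q}(g\wedge A)\ra$, $0\le q\le s$. It satisfies $N_0\le A$ and $\la N\ra\le A^2\la M^{p_\tau}\ra$. We use the Burkholder--Davis--Gundy inequalities with exponent $1/2$ in both directions, and then Doob's weak type inequality:
\begin{align*}
\E|N_s-N_0|&=2\E(N_0-N_s)_+\le2A^{1/2}\,\E|N_s-N_0|^{1/2}\\
&\le CA\,\E\sup_{q\le s}|M_q^{p_\tau}-1|^{1/2}\le CA\,\omega(\tau)^{1/2}.
\end{align*}
By homogeneity, $\E|P_{\tau+s}u_0(0)-\theta|\le\E|P_\tau u_0(0)-\theta|$. Combining these bounds,
\[
\sup_s\E|P_\tau u_s(0)-\theta|\le\E|P_\tau u_0(0)-\theta|+2\E\big[(u_0+K-A)_+\big]_0+CA\,\omega(\tau)^{1/2}.
\]
Let $\tau\to\infty$ and then $A\to\infty$.
\end{proof}

The difference of two solutions satisfies a linear equation whose coefficient can be as large as $L$, which may exceed $\lambda_c$. The next lemma does not require this coefficient to be small. It uses only the cancellation between the positive and negative parts of the difference.

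\begin{lemma}\label{lem:sync}
Let $u$ and $u^\theta$ be driven by the same noise. Then $\E|u_t(0)-u^\theta_t(0)|\to0$ as $t\to\infty$, uniformly over laws of $u_0$ in a uniform family.
\end{lemma}

\begin{proof}
Put $D=u-u^\theta$ and $\mathscr D(t)=\E[\,|D_t|\,]_0$. For $t>0$ we have $\mathscr D(t)=\E|D_t(0)|$. Fix $t\ge0$ and $\tau>0$. After time $t$ we have $D=w^+-w^-$, where $w^\pm\ge0$ solve \eqref{eq:lin} with a common coefficient $|a|\le L$, starting from $(D_t)_\pm$ at time $t$. Put $N_s^\pm=P_{\tau-s}w^\pm_{t+s}(0)$. Since $|x-y|=x+y-2(x\wedge y)$,
\begin{equation}\label{eq:min}
2\E(N_\tau^+\wedge N_\tau^-)=\mathscr D(t)-\mathscr D(t+\tau),\qquad2\E(N_0^+\wedge N_0^-)=\mathscr D(t)-\E|P_\tau D_t(0)| .
\end{equation}
In particular, $\mathscr D$ is nonincreasing.

The $N^\pm$ are martingales with $\d\la N^\pm\ra_s\le c_1(N_s^\pm)^2\,\d s$, where $c_1=L^2f(0)$. Apply It\^o's formula to $(N^\pm+\epsilon)^{-1}$, use Gronwall's inequality, and let $\epsilon\downarrow0$. This gives $\E[1/N_\tau^\pm\mid\cF_t]\le e^{c_1\tau}/N_0^\pm$. On the event $N_0^+\wedge N_0^->0$, Jensen's inequality then yields
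\[
\E[N_\tau^+\wedge N_\tau^-\mid\cF_t]\ge\Big(\E\Big[\frac1{N_\tau^+}+\frac1{N_\tau^-}\,\Big|\,\cF_t\Big]\Big)^{-1}\ge\frac12e^{-c_1\tau}(N_0^+\wedge N_0^-).
\]
Together with \eqref{eq:min}, this shows that
\[
\mathscr D(t)\le\E|P_\tau D_t(0)|+2e^{c_1\tau}\big(\mathscr D(t)-\mathscr D(t+\tau)\big).
\]
Average over $t=0,\tau,\dots,(n-1)\tau$. Since $\mathscr D(0)\le2\theta$, we get
\[
\mathscr D(n\tau)\le\sup_s\E|P_\tau D_s(0)|+\frac{4\theta e^{c_1\tau}}n .
\]
Lemma \ref{lem:average}, applied to $u$ and to $u^\theta$, makes the first term small for large $\tau$. We then take $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:persist}]
By \eqref{eq:ui} and Lemma \ref{lem:average}, the laws of $u_s^\theta$, $s\ge0$, form a uniform family. Let $u^{(s)}$ be the solution started from $\theta$ at time $-s$. For $s'>s$, the field $u^{(s')}_{-s}$ has its law in this family and is independent of the later noise. Lemma \ref{lem:sync} therefore shows that $u_t^{(s)}(x)$ is Cauchy in $L^1(\P)$ as $s\to\infty$, uniformly in $x$. Since $\rho$ is integrable, the convergence also holds in $L^1(\P;\cX)$.

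The limit $U^\theta$ is stationary in space and time and has mean $\theta$. By \eqref{eq:contract}, for $r<t$ the field $U_t^\theta$ is the solution started from $U_r^\theta$ at time $r$. Hence $\pi_\theta$ is invariant. The noise is Gaussian and $f$ vanishes at infinity, so the noise is mixing under spatial translations. As $U^\theta$ is a translation covariant function of the noise, $\pi_\theta$ is ergodic. This proves (i).

By (i) and a shift in time, $\E|u_t^\theta(x)-U_t^\theta(x)|\to0$. Part (ii) now follows from Lemma \ref{lem:sync}.

For (iii), we first consider an ergodic $u_0$ with infinite mean. By \eqref{eq:ui}, the variables $[U_0^\theta]_0/\theta$ with $\theta\ge K$ are uniformly integrable. They have mean one, so there is $c_2>0$ such that $\P([U_0^\theta]_0>\theta/2)\ge c_2$ for all $\theta\ge K$. For each $\theta$, some truncation $u_0\wedge A$ has mean $\theta$. By (ii) and monotonicity,
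\begin{equation}\label{eq:escape}
\liminf_{t\to\infty}\P([u_t]_0>R)\ge c_2\qquad\text{for every }R .
\end{equation}

Let $\pi$ be a homogeneous invariant measure, and decompose it into ergodic laws. If those with infinite mean have total weight $\eta$, then \eqref{eq:escape} and Fatou's lemma give $\pi\{g:[g]_0>R\}\ge c_2\eta$ for every $R$. Hence $\eta=0$. Now evolve each component and let $t\to\infty$. By (ii) and dominated convergence, $\pi$ is a mixture of the $\pi_\theta$. Conversely, $\theta\mapsto\pi_\theta$ is continuous by \eqref{eq:contract}, and every mixture of these measures is homogeneous and invariant.
\end{proof}

\section{Proofs of the other theorems}\label{sec:rest}

We split the solution according to the cube from which its mass comes. Let $a=\sigma(u)/u$, and for $j\in\Z^d$ let $w^j$ solve \eqref{eq:lin} with this coefficient and with initial datum $u_0\chi_j$. By Lemma \ref{lem:basic}, $w^j\ge0$ and $\sum_jw^j\le u$.

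Suppose that $\Psi\ge0$, that $\Psi(0)=0$, and that $\Psi(z)/z$ is nondecreasing. Then $\Psi$ is nondecreasing and superadditive. If $u_0$ is homogeneous, then $\E\Psi([w_T^j]_k)$ depends only on $k-j$. Therefore
\begin{equation}\label{eq:transport}
\E\Psi([u_T]_0)\ge\sum_j\E\Psi([w_T^j]_0)=\sum_k\E\Psi([w_T^0]_k).
\end{equation}
The first lemma compares $w^0$ with the PAM when the initial cube carries a large mass.

\begin{lemma}\label{lem:peak}
Let $0<\lambda<\sL$, $T>0$, $\gamma>d/(d+\alpha)$ and $\eta>0$. There is $K>0$ with the following property. If $u_0\in\cX$ is nonrandom, $z:=[u_0]_0\ge K$ and $g:=u_0\chi/z$, then
\[
z^{-\gamma}\sum_k\E\big([w_T^0]_k^\gamma\big)\ \begin{cases}\le S_\gamma(T,g)+\eta&\text{if }\gamma<1,\\ \ge S_\gamma(T,g)-\eta&\text{if }\gamma>1.\end{cases}
\]
\end{lemma}

\begin{proof}
Choose $K_0>0$ such that $\sigma(y)\ge\lambda y$ for $y\ge K_0$. Put $\epsilon=K_0/K$ and $w=w^0/z$. Wherever $w\ge\epsilon$ we have $u\ge K_0$, and hence $a\ge\lambda$. Let $w'$ solve \eqref{eq:lin} with initial datum $g$ and coefficient $a'=a\vee\lambda\le L$. By Theorem \ref{thm:comp}(ii) and duality, $\sum_k\E([w'_T]_k^\gamma)$ is at most $S_\gamma(T,g)$ if $\gamma<1$, and at least $S_\gamma(T,g)$ if $\gamma>1$.

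It remains to compare $w'$ with $w$. We have $|a'w'-aw|\le L|w'-w|+\lambda\epsilon$. Let $m=\gamma\vee2$. By \eqref{eq:conv}, the bounded function
\[
e(t)=\sup_x\frac{\|w_t'(x)-w_t(x)\|_m}{P_t(1+g)(x)},\qquad 0<t\le T,
\]
satisfies $e(t)^2\lesssim\int_0^t(e(s)+\epsilon)^2\,\d s$. Hence $e(T)\lesssim\epsilon$. By Lemma \ref{lem:basic}(i), both $[w_T]_k$ and $[w'_T]_k$ have $L^m(\P)$ norm at most $C\rho(k)$. It follows that
\[
\sum_k\E\big|[w_T']_k^\gamma-[w_T]_k^\gamma\big|\lesssim\sum_k\big(\epsilon\wedge\rho(k)\big)^{\gamma\wedge1},
\]
with a constant that does not depend on $u_0$ or $K$. The right side tends to zero as $K\to\infty$.
\end{proof}

The second lemma shows that any positive mass can become large. This is the only place where we use that $\sigma$ has no positive zeros.

\begin{lemma}\label{lem:reach}
Suppose that $\sL>0$. For all $\epsilon,K>0$ and $T\ge1$, there is $c>0$ such that $\P([u_t]_0\ge K)\ge c$ whenever $1\le t\le T$ and $u_0\in\cX$ is nonrandom with $[u_0]_0\ge\epsilon$.
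\end{lemma}

\begin{proof}
By monotonicity we may assume that $u_0/\epsilon\in\cP$. Put $\delta=b_T\epsilon/2$ and $c_1=\inf_{z\ge\delta}\sigma(z)/z>0$. Then $\sigma(z)\ge c_1(z-\delta)$ for all $z\ge0$. For $A>0$, let $\mathcal E_t$ be the stochastic exponential of $A\int_0^t\!\int\chi(x)F(\d s\,\d x)$, and put $y(t)=\E(\mathcal E_t[u_t]_0)$. Lemma \ref{lem:basic}(ii) and It\^o's product rule give
\[
y(t)=\la u_0,P_t\chi\ra+A\int_0^t\E\big[\mathcal E_s\,\la\sigma(u_s)P_{t-s}\chi,f*\chi\ra\big]\,\d s .
\]
The integrand is nonnegative, so $y\ge2\delta$ on $[0,T]$ by \eqref{eq:b}. Using \eqref{eq:b} again,
\[
y(t)\ge Ab_T^2c_1\int_0^t\big(y(s)-\delta\big)\,\d s\ge Ab_T^2c_1\delta\,t .
\]
Choose $A$ so that $y\ge2K$ on $[1,T]$. By H\"older's inequality,
\[
2K\le y(t)\le K+\|\mathcal E_T\|_4\,\big\|[u_t]_0\big\|_4\,\P([u_t]_0\ge K)^{1/2}.
\]
Lemma \ref{lem:basic}(i) gives $\|[u_t]_0\|_4\lesssim\epsilon$, and the result follows.
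\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extinct}]
A bounded initial datum lies below a constant. We may therefore assume that $u_0$ is homogeneous with mean $\theta<\infty$. Choose $\lambda\in(\lambda_c,\sL)$. Since $\lambda_c\ge\lambda_{m_0}$, Theorem \ref{thm:finite}(ii) and Lemma \ref{lem:peak} provide $T$, $K$ and $\gamma,\kappa\in(0,1)$ such that
\[
\E\Big[\sum_k[w_T^0]_k^\gamma\,\Big|\,u_0\Big]\le\kappa z^\gamma\qquad\text{whenever }z=[u_0]_0\ge K .
\]
Take
\[
\Psi(z)=\big(z-K^{1-\gamma}z^\gamma\big)_+ .
\]
This function vanishes on $[0,K]$, and $\Psi(z)/z$ is nondecreasing. The conditional mean of $\sum_k[w_T^0]_k$ is $z$. So for $z\ge K$,
\[
\E\Big[\sum_k\Psi([w_T^0]_k)\,\Big|\,u_0\Big]\ge z-\kappa K^{1-\gamma}z^\gamma\ge\Psi(z)+(1-\kappa)K .
\]
We insert this in \eqref{eq:transport}, with $u_t$ as the initial datum, and obtain
\[
\E\Psi([u_{t+T}]_0)\ge\E\Psi([u_t]_0)+(1-\kappa)K\,\P([u_t]_0\ge K).
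\]
But $0\le\E\Psi([u_t]_0)\le\theta$ for all $t$. Integrating in $t$ gives
\[
\int_0^\infty\P([u_t]_0\ge K)\,\d t\le\frac{T\theta}{(1-\kappa)K}<\infty .
\]
By Lemma \ref{lem:reach} and the Markov property, for every $\epsilon>0$,
\[
\P([u_t]_0\ge\epsilon)\le C_\epsilon\int_{t+1}^{t+2}\P([u_s]_0\ge K)\,\d s\longrightarrow0 .
\]
Finally, Jensen's inequality and \eqref{eq:cubes} give
\[
\E[u_{t+1}(0)\wedge1]\le\E[P_1u_t(0)\wedge1]\le\sum_k\E\big[(C\rho(k)[u_t]_k)\wedge1\big].
\]
The $k$th term tends to zero and is at most $C\theta\rho(k)$, so the sum tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
If $\sU<\lambda<\lambda_m$, the first claim follows from monotonicity and \eqref{eq:ui} with $\Phi(z)=z^m$.

Suppose that $\lambda_m<\lambda<\sL$. Theorem \ref{thm:finite}(i) and Lemma \ref{lem:peak} provide $T$ and $K$ such that $\E[\sum_k[w_T^0]_k^m\mid u_0]\ge3z^m$ whenever $z=[u_0]_0\ge K$. Take $\Psi(y)=y^m\mathbf 1_{\{y\ge K\}}$, so that $\Psi(y)\ge y^m-K^{m-1}y$. For $z\ge K$,
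\[
\E\Big[\sum_k\Psi([w_T^0]_k)\,\Big|\,u_0\Big]\ge3z^m-K^{m-1}z\ge2\Psi(z).
\]
By \eqref{eq:transport}, $\E\Psi([u_{t+T}]_0)\ge2\E\Psi([u_t]_0)$ for all $t$. Since $\P([u_0]_0\ge\epsilon)>0$ for some $\epsilon>0$, Lemma \ref{lem:reach} bounds $\E\Psi([u_t]_0)$ away from zero for $1\le t\le T+1$. Hence $\E[u_t(x)^m]\ge\E\Psi([u_t]_0)\ge c\,2^{t/T}$ for $t\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pam}]
Suppose that \eqref{eq:frac} holds, and let $\kappa<1$ be the supremum there. Split $v_t^\chi$ into its restrictions to unit cubes. Linearity, the Markov property and the subadditivity of $z^\gamma$ give $S_\gamma(t+T,\chi)\le\kappa S_\gamma(t,\chi)$. Thus $\E[M_{nT}^\gamma]\le\kappa^n$. Moreover $\E[M_t^\gamma]$ is nonincreasing in $t$, and by Jensen's inequality and \eqref{eq:cubes},
\[
\E[Z_{t+1}(0)^\gamma]\le\E\big[(P_1Z_t(0))^\gamma\big]\lesssim\E[M_t^\gamma]\sum_k\rho(k)^\gamma .
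\]
So $\E[Z_t(0)^\gamma]$ decays exponentially, and $Z_t(0)$ is not uniformly integrable. By Theorem \ref{thm:finite}(ii), this applies to every $\lambda>\lambda_{m_0}$. It follows that $\lambda_c\le\lambda_{m_0}\le\lambda_m\le\lambda_c$ for $1<m\le m_0$.

The It\^o isometry gives $\E[Z_t(0)^2]\le1+\lambda^2\int_0^tP_{2(t-s)}f(0)\,\E[Z_s(0)^2]\,\d s$. By \eqref{eq:green}, we conclude that $\lambda_c\ge\lambda_2>0$.

To see that $\lambda_c<\infty$, let $X=\int_0^2\!\int\chi(x)F(\d s\,\d x)$. For $g\in\cP$, the entropy inequality and \eqref{eq:b} give
\[
H_2(g)\ge\E[M_2^gX]-\log\E e^X=\lambda\int_0^2\la P_sg,f*\chi\ra\,\d s-\cQ(\chi)\ge2\lambda b_2^2-\cQ(\chi).
\]
By Lemma \ref{lem:crit}, \eqref{eq:frac} holds with $T=2$ for all large $\lambda$.
\end{proof}

\section{Extensions and open cases}\label{sec:ext}

We close with three comments on the hypotheses.
\begin{itemize}
\item The proof of Theorem \ref{thm:persist} allows $\sigma$ to have positive zeros. Apart from the Lipschitz condition and $\sigma(0)=0$, it needs only that $0\le\sigma(z)\le\lambda(z+K)$ for some $K$ and some $\lambda$ at which the PAM is uniformly integrable.

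\item The arguments also apply to the interacting diffusions of \cite{Shi,CG,GdH} on $\Z^d$, $d\ge3$, with nearest neighbor migration and independent Brownian motions. Take $\alpha=2$ and $f=\mathbf 1_{\{0\}}$, and replace cubes by sites. The scaling of the heat kernel at large times was used only for \eqref{eq:green}, \eqref{eq:shift}, the lower bound on $P_s\chi$ in Proposition \ref{prop:entropy}, and the logarithmic moment in Lemma \ref{lem:crit}. For the simple random walk, these follow from the local limit theorem and the linear growth of the variance.

\item We have not determined the phase when $\sL\le\lambda_c\le\sU$. Nor have we treated signed solutions or unbounded correlation functions, which some of the weak-noise results cited in the introduction allow.
\end{itemize}

\end{document}
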